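\documentclass{amsart}

\usepackage[vmargin=3cm, hmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{defi}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\hgt}{ht}

\title[Non-formality of the moduli space of curves]{Non-formality of the moduli space of curves and syzygies of the Faber--Zagier relations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  We prove that the moduli space of smooth complex curves of genus $g$
  is not formal when $g$ is sufficiently large. Voronov showed that it
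  is formal in the stable range. Beyond that range the kappa classes
  satisfy the Faber--Zagier relations, and each syzygy among these
  relations has a Massey product. We evaluate this Massey product on
  the circle bundle of a separating boundary divisor. A hard Lefschetz
  property removes the indeterminacy, the evaluation becomes a residue
  on a conic, and a dimension count produces a syzygy for which the
  residue is not zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M_g$ be the moduli stack of smooth complex curves of genus
$g\geq 2$. It is a classifying space for the mapping class group of a
closed surface. The Miller--Morita--Mumford classes define a ring map
\[
\Lambda=\Q[\kappa_1,\kappa_2,\dots]\longrightarrow H^*(\M_g;\Q),
\]
which is an isomorphism in the stable range by the theorem of Madsen
and Weiss \cite{MW}. We give $\kappa_l$ degree $l$ in $\Lambda$. From
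degree about $g/3$ onwards the map has a kernel, which contains the
\emph{Faber--Zagier relations} \cite{PP,PPZ}.

A space is \emph{formal} if its algebra of rational polynomial forms is
quasi-isomorphic to its cohomology ring. Compact K\"ahler manifolds are
formal \cite{DGMS}. So are the moduli spaces $\Mb_{g,n}$ of stable
curves, even as a modular operad \cite{GNPR}. Smooth open varieties
need not be formal. For the moduli spaces of smooth curves Voronov
\cite{Vo} proved the following.

\begin{Thm}\label{stable}
  The space $\M_{g,n}$ is $k$-formal for $g\geq 2k+3$, and the limiting
  rational homotopy type as $g\to\infty$ is formal.
\end{Thm}

This leaves open whether $\M_g$ itself is formal, that is, whether the
rational homotopy type of the mapping class group is a formal
consequence of its cohomology ring. To our knowledge no genus was known
in which formality fails. We show that it fails in all but finitely
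many.

\begin{Thm}\label{main}
  For all sufficiently large $g$, the space $\M_g$ is not formal. More
  precisely, there is a syzygy among the Faber--Zagier relations, of
  some degree $d$ with $0.6895\,g\leq d\leq 0.69\,g$, whose Massey
  product in $H^{2d-1}(\M_g)$ does not contain zero. The same holds for
  the universal curve $\M_{g,1}$ and for every subgroup of finite index
  in the mapping class group.
\end{Thm}

The Massey product of a syzygy is defined in Section \ref{sec:circle}.
The way it is detected, by dividing by the Euler class of a circle
bundle below the middle degree, is familiar from non-formal Sasakian
manifolds \cite{BFMT} and from the Bianchi--Massey tensor of Crowley
and Nordstr\"om \cite{CN}. The closest work on $\M_g$ is Pixton's proof
that the tautological ring of $\M_{25}$ is not Gorenstein \cite{Pi2}.
It uses the same boundary divisors and Hodge classes as we do, together
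with divisibility by $\psi'+\psi''$, in order to detect an even class
by a computer search. Our Lefschetz property comes from the Descent
Lemma of Cattani, Kaplan and Schmid \cite{CKS,Ca}; Li and Zheng
\cite{LZ} have recently extended that lemma to characteristic classes
of nef bundles. The description of the relations by a cubic polynomial
reflects their origin in the $A_2$ singularity \cite{PPZ} and the
dictionary between spectral curves and cohomological field theories
\cite{DOSS}. Negative powers of $\psi$ in Faber's intersection numbers
were used earlier in \cite{GKLS}.

We make no attempt to estimate the genus from which Theorem \ref{main}
holds; the bound that could be extracted from the proof is very large.
The argument says nothing about small genus, and it does not treat
$\M_{g,n}$ for $n\geq2$.

\subsection{Outline of the proof}

Suppose that $\sum a_\alpha\rho_\alpha=0$ in $\Lambda$, where each
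$\rho_\alpha$ is a relation on $\M_g$. The Dehn twist about a
separating curve gives a circle bundle over
$\M_{h',1}\times\M_{h'',1}$ that maps to $\M_g$, with Euler class
$e=\psi'+\psi''$. Contraction with the circle action is a derivation of
degree $-1$ on a model of this bundle. If $\M_g$ is formal, this
derivation turns primitives of the $\rho_\alpha$ into classes
$b_\alpha$ with
\[
e\,b_\alpha=\rho_\alpha,\qquad \sum a_\alpha b_\alpha=0 .
\]
We know very little about the cohomology in which the $b_\alpha$ live.
However, after multiplying by Hodge classes $e$ satisfies the hard
Lefschetz theorem, so $b_\alpha$ is unique as long as $\rho_\alpha$ has
degree less than $g/2$. It can then be written down, and the
intersection numbers of $\sum a_\alpha b_\alpha$ are residues on a
conic.

It remains to find a syzygy among relations of degree less than $g/2$
with a non-zero residue. We do not have a formula for one. As in
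Diophantine approximation, we construct it by counting dimensions and
then prove a non-vanishing statement for all the candidates at once.
The count succeeds because the candidates contain a high power of a
particular cubic form $\xi$.

Cohomology is taken with complex coefficients. A subscript $d$ on a
series with coefficients in a graded ring denotes its part of degree
$d$. The kappa classes on pointed spaces are those of Arbarello and
Cornalba.

\section{An obstruction to formality on a circle bundle}\label{sec:circle}

Let $X$ be a space with a ring map $\Lambda\to H^*(X)$ that doubles
degrees. Choose a commutative DG-algebra $\mathcal A$ modelling $X$ and
a lift $\Lambda\to\mathcal A$.

\begin{defi}
  A \emph{syzygy} of degree $d$ is a finite family of pairs
  $(a_\alpha,\rho_\alpha)$ of homogeneous elements of $\Lambda$, with
  $\deg a_\alpha+\deg\rho_\alpha=d$, such that each $\rho_\alpha$
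  vanishes in $H^*(X)$ and $\sum a_\alpha\rho_\alpha=0$ in $\Lambda$.
  Its \emph{Massey product} is the set of classes
  $[\sum a_\alpha y_\alpha]\in H^{2d-1}(X)$, where the
  $y_\alpha\in\mathcal A$ satisfy $dy_\alpha=\rho_\alpha$.
\end{defi}

This set is a coset of $\sum a_\alpha H^{2\deg\rho_\alpha-1}(X)$. It
does not depend on the lift, because two lifts are joined by a homotopy
$\Lambda\to\mathcal A[t,dt]$ and primitives extend along the homotopy.
It is therefore independent of the model and natural in $X$. If $X$ is
formal it contains zero, since we may take $\mathcal A=H^*(X)$ and
$y_\alpha=0$.

For $h\geq2$ let $X_h$ be a smooth projective variety with a
generically finite surjective map to $\Mb_{h,1}$, such that the
preimage of the boundary is a simple normal crossing divisor. Write
$X_h^\circ$ for the preimage of $\M_{h,1}$. We will make a particular
choice of $X_h$ in the next section. Let $\lambda_k=c_k(\E)$ be the
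Chern classes of the Hodge bundle, and put
\[
R_h=H^*(X_h)/\Ann(\lambda_h\lambda_{h-1}).
\]
The class $\lambda_h\lambda_{h-1}$ is non-zero and vanishes on every
boundary divisor \cite{Fa}. The kernel of restriction to $X_h^\circ$ is
spanned by the Gysin images of the boundary components \cite{De}. Hence
\emph{a class that vanishes on $X_h^\circ$ is zero in $R_h$}. The same
holds for products.

Write $g=h'+h''$ with $h',h''\geq2$. We use primes and double primes
for classes from the two factors of $X_{h'}\times X_{h''}$. Put
$e=\psi'+\psi''$, and map $\Lambda$ to $R_{h'}\otimes R_{h''}$ by
$\kappa_l\mapsto\kappa_l'+\kappa_l''$.

\begin{prop}\label{circle}
  If the Massey product of a syzygy on $\M_g$ contains zero, then there
  are classes $b_\alpha\in R_{h'}\otimes R_{h''}$, of cohomological
  degree $2\deg\rho_\alpha-2$, with $e\,b_\alpha=\rho_\alpha$ and
  $\sum a_\alpha b_\alpha=0$.
\end{prop}

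\begin{proof}
  Let $Y\to X^\circ=X_{h'}^\circ\times X_{h''}^\circ$ be the unit
  normal bundle of the gluing map. Smoothing the node gives a map
  $Y\to\M_g$ under which $\kappa_l$ pulls back to
  $\kappa_l'+\kappa_l''$. A model of $Y$ is obtained from a model of
  $X^\circ$ by adjoining a generator $\theta$ of degree one with
  $d\theta=e$. The operator $\Delta=\partial/\partial\theta$ is a
  derivation of degree $-1$ that anticommutes with $d$. It is
  $\Lambda$-linear if we represent the kappa classes on $X^\circ$.

  By naturality there are primitives
  $y_\alpha=c_\alpha+\theta b_\alpha$ of the $\rho_\alpha$ such that
  $\sum a_\alpha y_\alpha$ is exact. The equation
  $dy_\alpha=\rho_\alpha$ says that $b_\alpha=\Delta y_\alpha$ is closed
  and that $e\,b_\alpha=\rho_\alpha$ in $H^*(X^\circ)$. Applying
  $\Delta$ shows that $\sum a_\alpha b_\alpha$ is exact.

  Deligne's bigrading of the mixed Hodge structure on $H^*(X^\circ)$ is
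  multiplicative, and $e$, $a_\alpha$, $\rho_\alpha$ are algebraic
  classes. So both equations still hold if we replace $b_\alpha$ by its
  component of type $(k,k)$, where $k=\deg\rho_\alpha-1$. This
  component has lowest weight, so it extends to $X_{h'}\times X_{h''}$.
  The extensions satisfy the two equations in $R_{h'}\otimes R_{h''}$.
\end{proof}

\section{A hard Lefschetz property for $\psi$}

We use the Descent Lemma in the following form \cite[Lemma 1.16]{CKS},
\cite[Theorem 3.2 and Remark 3.3]{Ca}. If $G$ is smooth and projective
of dimension $n$ and $\gamma$ is a nef class, then every ample class
satisfies the hard Lefschetz theorem on $H^*(G)/\Ann(\gamma^k)$, with
middle degree $n-k$. We also need that $\psi$ is nef and that
$\kappa_1=12\lambda_1-\delta+\psi$ is ample on $\Mb_{h,1}$
\cite[Chapter XIV]{ACG}, that $\E$ is nef \cite{Ko}, and that
$c(\E)c(\E^\vee)=1$ \cite{Mu}.

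\begin{prop}\label{HL}
  One can choose $X_h$ so that
  $\psi^k:R_h^{h-1-k}\to R_h^{h-1+k}$ is an isomorphism for all
  $k\geq0$. Consequently, multiplication by $e$ is injective on
  $R_{h'}\otimes R_{h''}$ in cohomological degrees at most $g-3$.
\end{prop}

\begin{proof}
  We first find an ample class that equals $\psi$ modulo boundary
  divisors. Start with a smooth projective variety that is finite over
  $\Mb_{h,1}$ \cite[Chapter XVI]{ACG}. Let $L$ be the cotangent line at
  the marked point, and let $J$ be the bundle of $(2h-2)$-jets of
  differentials there. It is filtered with quotients $L,\dots,L^{2h-1}$,
  so $J^\vee\otimes L^{2h-1}$ is nef. A non-zero differential on a
  smooth curve has only $2h-2$ zeros, so $J^\vee\to\E^\vee$ is
  surjective over the interior. Obtain $X_h$ by blowing up inside the
  boundary until the boundary has simple normal crossings and this
  quotient extends to a quotient bundle of $J^\vee$. Twist the extension
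  by $L^{2h-1}$ and take its determinant. This is a nef class, equal to
  $h(2h-1)\psi-\lambda_1$ modulo boundary divisors. Also, $\kappa_1$
  minus a small exceptional divisor is ample on $X_h$, and it equals
  $12\lambda_1+\psi$ modulo boundary divisors. A positive combination
  of the two is an ample class $\omega$ with $\omega=\psi$ in $R_h$.

  Next let $\pi:G\to X_h$ be the Grassmannian of rank two quotients
  $\mathcal Q$ of $\E$. It has dimension $5h-6$. Let $t_1,t_2$ be the
  Chern roots of $\mathcal Q$. The class $\gamma=t_1+t_2$ is nef and
  relatively ample. If $\mathcal S$ is the kernel of
  $\E\to\mathcal Q$, then $\mathcal S\oplus\mathcal S^\vee$ has rank
  $2h-4$ and total Chern class $(1-t_1^2)^{-1}(1-t_2^2)^{-1}$. So the
  components of this series of degrees $2h-2$ and $2h$ vanish. The
  quotient of $\Q[t_1,t_2]^{S_2}$ by these two polynomials is the
  cohomology ring of the Grassmannian of isotropic planes in a
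  symplectic space of dimension $2h$. Its top degree is $4h-5$, and it
  is spanned in that degree by $\gamma^{4h-5}$.

  It follows that $c_1(\mathcal Q)$ and $c_2(\mathcal Q)$ annihilate
  $\gamma^{4h-5}$, and that the Schur class
  $s_{(2h-2,2h-3)}(\mathcal Q)$ is a multiple of $\gamma^{4h-5}$. The
  Gysin formula for Grassmann bundles gives
  \[
  \pi_*s_{(2h-2,2h-3)}(\mathcal Q)=s_{(h,h-1)}(\E)=\lambda_h\lambda_{h-1},
  \]
  where the second equality uses $c(\E^\vee)^{-1}=c(\E)$. So
  $\pi_*\gamma^{4h-5}$ is a non-zero multiple of
  $\lambda_h\lambda_{h-1}$. The Chern classes of $\mathcal Q$ generate
  $H^*(G)$ over $H^*(X_h)$, and Poincar\'e duality now gives
  \[
  H^*(G)/\Ann(\gamma^{4h-5})\cong R_h ,
  \]
  with $\gamma$ mapping to zero. Apply the Descent Lemma to the ample
  class $\pi^*\omega+\gamma$, whose image is $\psi$. The last assertion
  follows because a tensor product of $\mathfrak{sl}_2$-modules is an
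  $\mathfrak{sl}_2$-module, here with middle degree $g-2$.
\end{proof}

\section{Compatibility of the relations with the separating divisors}

Put $x=w^3-3w$ and $V=\Q[w]/\Q[x]$. Let $z$ be the operator
$\varphi\mapsto\int\varphi\,dx$ on $V$. The elements $z^kw$ and
$z^kw^2$, for $k\geq0$, form a basis of $V$. We give them
\emph{heights} $3k$ and $3k+1$, one less than their degrees in $w$. The
height of a monomial in $\Sym V$ is the sum of the heights of its
factors. The involution $(\iota\varphi)(w)=-\varphi(-w)$ anticommutes
with $z$ and acts on a monomial $s$ by $(-1)^{\hgt s}$.

We will consider functions of a variable $\varphi\in V$, expanded at
the point $\varphi=w$. For $s\in\Sym V$ let $\partial_s$ be the
corresponding differential operator with constant coefficients. For
$l\geq1$ let $D_l$ be the linear vector field whose value at $\varphi$
is $z^l\varphi$. The $D_l$ commute with each other.

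The critical points of $x$ are $w=\zeta$ with $\zeta=\pm1$. Near each
of them choose the coordinate $y=w-\zeta+\cdots$ with
$x=x(\zeta)+3\zeta y^2$. For a power series $F=\sum F_kz^k$ put
\[
\widehat F=\sum_{k}F_k\,(6\zeta)^k\frac{y^{2k+1}}{(2k+1)!!},
\]
so that $\partial_x\widehat{zF}=\widehat F$. Define
$T^\zeta\varphi=\sum T_k^\zeta(\varphi)z^k$ by requiring
$\widehat{T^\zeta\varphi}$ to be the part of $\varphi$ that is odd in
$y$. Then
\[
T^\zeta(z\varphi)=z\,T^\zeta\varphi,\qquad
(T^-\varphi)(z)=(T^+\iota\varphi)(-z).
\]
Up to normalization, $T^\zeta\varphi$ is the formal Gaussian integral
of $e^{-(x-x(\zeta))/z}d\varphi$. Expanding the cubic term of the
exponent gives
\[
T^\zeta w=A(\zeta z/1728),\qquad T^\zeta(w^2/2)=-\zeta B(\zeta z/1728),
\]
where
\[
A(z)=\sum_k\frac{(6k)!}{(3k)!(2k)!}z^k,\qquad
B(z)=\sum_k\frac{6k+1}{6k-1}\frac{(6k)!}{(3k)!(2k)!}z^k
\]
are the Faber--Zagier series. They satisfy $A(z)B(-z)+A(-z)B(z)=-2$.

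For a series $F$ with $F_0$ invertible, write
$\log(F/F_0)=\sum f_lz^l$ and put $\kappa(F)=\exp(-\sum f_l\kappa_l)$.
Then $\kappa(FG)=\kappa(F)\kappa(G)$. The coefficients of $\kappa(F)$,
as a power series in the $F_k/F_0$, form a basis of $\Lambda$. Define
\begin{align*}
  \Omega&=\sum_\zeta\zeta^{g-1}\,T_0^\zeta(\varphi)^{2-2g}\,\kappa(T^\zeta\varphi),\\
  \Omega^h(f)&=\sum_\zeta\zeta^{h-1}\,T_0^\zeta(\varphi)^{1-2h}\,\kappa(T^\zeta\varphi)\,(T^\zeta f)(\psi)
  \qquad (f\in V).
\end{align*}
These are functions of $\varphi$ with coefficients in $\Lambda$ and
$\Lambda[\psi]$. Note that $D_l\Omega=-\kappa_l\Omega$.

\begin{Thm}[Pandharipande--Pixton--Zvonkine]\label{FZ}
  Let $s$ be a monomial and let $f$ be $w$ or $w^2$. At $\varphi=w$:
  \begin{enumerate}
  \item $\partial_s\Omega_d$ vanishes in $H^*(\M_g)$ if
    $\hgt s\leq 3d-g$;
  \item $\partial_s\Omega^h(f)_d$ vanishes in $H^*(\M_{h,1})$ if
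    $\hgt s+\hgt f\leq 3d-h$.
  \end{enumerate}
\end{Thm}

This is \cite[Corollary 2]{PPZ} restricted to smooth curves. To
translate, note that the two summands in (2) cancel unless
$\hgt s+\hgt f\equiv 3d-h-1\pmod 2$. In that case
$3d\geq h+1+\hgt s+\hgt f$, and the class is a multiple of the
restriction of Pixton's relation \cite[Section 2]{Pi1}. Its partition
consists of the positive heights of the factors of $s$, and its leg has
index $\hgt f$. Factors of $s$ equal to $w$ only contribute scalars, by
homogeneity. Case (1) is the same without the leg, and gives the
Faber--Zagier relations.

We describe syzygies by differential operators
\[
\sigma=\sum_\alpha\partial_{s_\alpha}\circ D^\alpha,
\]
where $s_\alpha\in\Sym V$ and $D^\alpha=D_{l_1}\cdots D_{l_j}$ is a
monomial. Put $n_\alpha=l_1+\dots+l_j$ and
$a_\alpha=(-1)^j\kappa_{l_1}\cdots\kappa_{l_j}$. We write $\sigma(f)$
for the value of $\sigma f$ at $\varphi=w$. There is a unique
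$\widetilde\sigma\in\Sym V$ with
$\sigma(f)=(\partial_{\widetilde\sigma}f)(w)$ for all $f$.

\begin{defi}\label{admissible}
  The operator $\sigma$ is \emph{$d$-admissible} if:
  \begin{enumerate}
  \item $d-n_\alpha\leq(g-1)/2$ for all $\alpha$;
  \item every monomial of $s_\alpha$ has height at most
    $3(d-n_\alpha)-g-1$, and congruent to that number modulo $2$;
  \item $\sigma\big(T_0^\zeta(\varphi)^{2-2g}\kappa(T^\zeta\varphi)_d\big)=0$
    in $\Lambda$ for $\zeta=\pm1$.
  \end{enumerate}
\end{defi}

In that case $\rho_\alpha=(\partial_{s_\alpha}\Omega_{d-n_\alpha})(w)$
is a relation on $\M_g$, and
$\sum a_\alpha\rho_\alpha=\sigma(\Omega_d)=0$. So $\sigma$ determines a
syzygy of degree $d$. By (2), the monomials of $\widetilde\sigma$ have
height at most $3d-g-1$, and congruent to it modulo $2$.

Let $C$ be the affine conic of triples $(w_1,w_2,w_3)$ that are the
three roots of $w^3-3w=x$ for some $x$. It is given by
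$w_1+w_2+w_3=0$ and $w_1^2+w_1w_2+w_2^2=3$. The function $w_1-w_2$ has
simple zeros at the two points $P_\zeta=(\zeta,\zeta,-2\zeta)$. For
$\nu=2,3$ and $l\geq0$ put
\[
Y_\nu(\varphi)=\varphi(w_1)-\varphi(w_\nu),\qquad
v_{\nu,l}=Y_\nu(z^l\varphi)/Y_\nu(\varphi).
\]
We regard the $v_{\nu,l}$ with $l\geq1$ also as indeterminates of
\emph{weight} $l$. For an odd integer $N$, a polynomial $\Phi_2$ in the
$v_{2,l}$ and a polynomial $\Phi_3$ in the $v_{3,l}$, define
\begin{equation}\label{tau}
  \tau_N(\Phi_2\Phi_3)=\sigma\Big(\Res_{P_+}\Phi_2\,Y_2^{-N}\,d\big(\Phi_3\,Y_3^{-N'}\big)\Big),
  \qquad N'=2g-2-N .
\end{equation}
Here $d$ is the differential along $C$. Extend $\tau_N$ linearly to all
polynomials in the $v_{\nu,l}$.

\begin{prop}\label{residue}
  Let $\sigma$ be $d$-admissible, and suppose that the Massey product
  of its syzygy contains zero. Then $\tau_N(\Phi)=0$ for every odd $N$
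  with $3\leq N\leq 2g-5$ and every $\Phi$ that is homogeneous of
  weight $g-1-d$.
\end{prop}

\begin{proof}
  Write $N=2h'-1$ and $N'=2h''-1$.

  \emph{Step 1: dividing the relations by $e$.} Work in the free ring
  $\mathcal F=\Lambda'\otimes\Lambda''[\psi',\psi'']$, and put
  \[
  \Xi=\Omega^{h'}(w)\,\Omega^{h''}(w^2/2)+\Omega^{h'}(w^2/2)\,\Omega^{h''}(w).
  \]
  The identity between $A$ and $B$ shows that, modulo $e$,
  \[
  (T^{\zeta'}w)(\psi')\,(T^{\zeta''}\tfrac{w^2}{2})(\psi'')
  +(T^{\zeta'}\tfrac{w^2}{2})(\psi')\,(T^{\zeta''}w)(\psi'')
  \equiv 2\zeta'\delta_{\zeta'\zeta''}.
  \]
  Hence $\Xi=2\Omega-e\beta$ for a function $\beta$ with coefficients in
  $\mathcal F$, and $D_l\beta=-(\kappa_l'+\kappa_l'')\beta$.

  Suppose that $\hgt s\leq3k-g$. Expand $\partial_s\Xi_k$ by the
  Leibniz rule. In each term at least one of the two factors satisfies
  the inequality of Theorem \ref{FZ}(2), so $\partial_s\Xi_k$ vanishes
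  in $R_{h'}\otimes R_{h''}$ at $\varphi=w$. Thus
  $e\,(\partial_{s_\alpha}\beta_{d-n_\alpha-1})(w)=2\rho_\alpha$ in that
  ring. By condition (1) and Proposition \ref{HL}, the classes
  $b_\alpha$ of Proposition \ref{circle} must be
  $\frac12(\partial_{s_\alpha}\beta_{d-n_\alpha-1})(w)$. We conclude
  that $\sigma(\beta_{d-1})=0$ in $R_{h'}\otimes R_{h''}$. On the other
  hand, condition (3) gives
  \begin{equation}\label{free}
    e\,\sigma(\beta_{d-1})=-\sigma(\Xi_d)\quad\text{in }\mathcal F .
  \end{equation}

  \emph{Step 2: intersection numbers.} Faber's intersection number
  formula \cite{GP,LX} states that
  \[
  \int_{\Mb_{h,n+1}}\psi_0^{k_0}\cdots\psi_n^{k_n}\lambda_h\lambda_{h-1}
  =\frac{|B_{2h}|}{2^{2h-1}(2h)!}\cdot\frac{(2h-2+n)!}{\prod_j(2k_j-1)!!}
  \]
  when $\sum k_j=h-1+n$ and all $k_j\geq1$. By the string equation it
  also holds when $k_0=0$ and the other exponents are at least $2$. The
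  class $\kappa(F)$ is the sum over $n$ of the push-forwards of
  $\frac1{n!}\prod_{j=1}^n\psi_j(1-F(\psi_j)/F_0)$. Summing the binomial
  series therefore gives
  \begin{equation}\label{socle}
    \zeta^{h-1}\int_{\Mb_{h,1}}F_0^{1-2h}\kappa(F)f(\psi)\,\lambda_h\lambda_{h-1}
    =c_h\Res_{y=0}\frac{d\widehat f}{\widehat F^{\,2h-1}}
  \end{equation}
  for any series $f$, where $c_h\neq0$ depends only on $h$. We use
  \eqref{socle} to extend this functional to $\Lambda[\psi^{\pm1}]$, by
  setting $\widehat{f/z}=\partial_x\widehat f$.

  Let $I$ be the product of the two functionals on
  $\mathcal F[\psi'^{-1}]$. It is supported in degree $g-2$ and kills
  the multiples of $\psi''^{h''}$. So under $I$ we may use
  $e^{-1}=\sum_k(-\psi'')^k\psi'^{-k-1}$. Let $G'$ and $G''$ be series
  with constant term $1$ and indeterminate coefficients, the $l$-th
  having weight $l$. By Step 1, the operator $\sigma$ kills the part of
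  weight $g-1-d$ of
  \[
  W=I\big(\kappa'(G')\kappa''(G'')\,\Xi/e\big).
  \]

  We compute $W$ from \eqref{socle}. Let $\Theta$ be the part of
  $\frac12(w'w''^2+w'^2w'')$ that is odd in both $y'$ and $y''$. The
  numerator in the double residue is $d'd''\mathcal K$, where
  \[
  \mathcal K=\sum_k(-1)^k\partial_{x'}^{k+1}\partial_{x''}^{-k}\Theta\in\Q((y'))[[y'']].
  \]
  This is the unique odd--odd series with
  $(\partial_{x'}+\partial_{x''})\mathcal K=\partial_{x'}\partial_{x''}\Theta$;
  uniqueness is seen from the lowest term in $y''$. A direct calculation
  gives
  \[
  (\partial_{x'}+\partial_{x''})\log(w'-w'')
  =-3\,\partial_{x'}\partial_{x''}\tfrac12(w'w''^2+w'^2w'').
  \]
  So $-3\mathcal K$ is the odd--odd part of $\log(w'-w'')$. Near
  $P_\zeta$ we have $w_1=w(y)$ and $w_2=w(-y)$, and the odd part of
  $\varphi$ is $Y_2(\varphi)/2$. Up to a non-zero constant, $W$ is
  therefore the iterated residue on $C\times C$
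  \[
  \sum_{\zeta',\zeta''}\Res_{P'_{\zeta'}}\Res_{P''_{\zeta''}}
  \frac{1}{Y_2'(G'\varphi)^{N}\,Y_2''(G''\varphi)^{N'}}\;
  d'd''\log\frac{(w_1'-w_1'')(w_2'-w_2'')}{(w_1'-w_2'')(w_2'-w_1'')}.
  \]

  \emph{Step 3: moving the inner contour.} Each Taylor coefficient in
  $\varphi$, $G'$ and $G''$ is a rational form. The inner residues at
  $P''_\pm$ sum to minus the residues at the other poles. The finite
  ones are the points where $(w_1'',w_2'',w_3'')$ is a permutation of
  $(w_1',w_2',w_3')$. Since $N'$ is odd, they contribute $-d'$ of
  \begin{equation}\label{three}
    4\,Y_2^{-N'}+2\,Y_3^{-N'}+2\,(Y_2-Y_3)^{-N'},
  \end{equation}
  evaluated on $G''\varphi$ at the first point.

  The poles at infinity contribute nothing to the coefficients that we
  need. Give the $l$-th coefficients of $G'$ and $G''$ height $3l$. Only
  coefficients of total height at most
  $3(g-1-d)+(3d-g-1)=2g-4$ are involved. Suppose that heights $u'$ and
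  $u''$ fall on the two factors of the denominator. The inner residue at
  infinity is then $d'$ of a polynomial of degree at most $u''-N'$ on
  the first copy of $C$. The resulting outer form has no finite poles
  other than $P'_\pm$. It is $O(w^{u'+u''-2g+2})\,dw/w$ at infinity, so
  its residues at $P'_\pm$ sum to zero.

  The first term of \eqref{three} gives an outer residue at $P_\zeta$
  that depends only on $T^\zeta\varphi$. Its coefficients of weight
  $g-1-d$ are $T_0^\zeta(\varphi)^{2-2g}$ times polynomials of weight
  $d$ in the $T_k^\zeta/T_0^\zeta$. So $\sigma$ kills them by condition
  (3). The other two terms give equal residues, as one sees by
  exchanging $w_1$ and $w_2$. Finally, the substitution
  $(w,\varphi)\mapsto(-w,\iota\varphi)$ shows that the contributions of
  $P_+$ and $P_-$ agree up to the sign $(-1)^{(g-1-d)+(3d-g-1)}=1$.

  We conclude that $\sigma$ kills the part of weight $g-1-d$ of
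  \[
  \Res_{P_+}Y_2(G'\varphi)^{-N}\,d\big(Y_3(G''\varphi)^{-N'}\big).
  \]
  The coefficient of a monomial in $G'$ and $G''$ here is a non-zero
  multiple of the residue in \eqref{tau} for the corresponding monomial
  $\Phi_2\Phi_3$.
\end{proof}

\section{A syzygy among the relations of low degree}\label{sec:count}

Let $V_0\subset V$ be the span of $u_0=w$, $u_1=-w^2$ and $u_2=xw$, and
put
\[
\xi=u_0^2u_2-u_1^3+3u_0^2u_1\in\Sym^3V_0 .
\]
Its monomials have height $1$ or $3$. Write
$p_\nu(\varphi)=Y_\nu(\varphi)/(w_1-w_\nu)$. This is a polynomial on
$C$, whose degree for a basis element $\varphi$ is at most
$\hgt\varphi$. For $\varphi=\sum\varphi_ju_j\in V_0$ we have
\[
p_2=\varphi_0+\varphi_1w_3+\varphi_2x,\qquad
p_3=\varphi_0+\varphi_1w_2+\varphi_2x .
\]
As coordinates on $V_0$ we use the values $p$ and $q$ of $p_2$ and
$p_3$ at $P_+$, together with $r=\varphi_2$. Thus
$p=\varphi_0-2\varphi_1-2\varphi_2$ and
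$q=\varphi_0+\varphi_1-2\varphi_2$. The point $\varphi=w$ is $(1,1,0)$,
and
\begin{equation}\label{xi}
  \partial_\xi=(\partial_p+\partial_q)^2\partial_r-27\,\partial_p^2\partial_q .
\end{equation}

The \emph{depth} of $\varphi\in V$ is the order of vanishing of
$T^+\varphi$ at $z=0$. It is half the order of vanishing of
$p_2(\varphi)$ at $P_+$. A basis of $V$ adapted to this filtration has
at most one vector of each finite depth. Extend the filtration
multiplicatively to $\Sym V$. If $s$ has depth greater than $d$, then
$\partial_s$ kills any power of $T_0^+$ times any polynomial of weight
$d$ in $T_1^+,T_2^+,\dots$.

\begin{lem}\label{depth}
  The cubic $\xi$ has depth at least $2$.
\end{lem}

\begin{proof}
  For the vectors $\partial_q$, $\partial_r$ and
  $\partial_r-27\partial_q$, the function $p_2$ is
  $(w_3+2)/3$, $(w_3+2)(w_3-1)^2$ and $(w_3+2)^2(w_3-4)$. Since $w_3+2$
  has a double zero at $P_+$, these have depths $1$, $1$ and $2$. Now
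  write \eqref{xi} as
  $\partial_p^2(\partial_r-27\partial_q)+(2\partial_p+\partial_q)\partial_q\partial_r$.
\end{proof}

Fix a positive integer $t$ such that, with $m=7t$,
\begin{equation}\label{t}
  \Big(\frac{191}{192}\Big)^{4t}<\frac12,\qquad
  \frac{0.588^m}{4(m+1)^2}>\binom{3m+3}{3}\,0.578^m .
\end{equation}
From now on $O(1)$ denotes a quantity bounded independently of $g$. Put
$\mu=\lfloor0.056\,g\rfloor$. Let $\mathcal I$ be the set of pairs
$\alpha$ of multisets $\{l_1,\dots,l_{4t}\}$ and $\{k_1,\dots,k_{3t}\}$
of integers $\geq2$ such that
\[
0.191\,g\leq\sum l_j\leq0.192\,g,\qquad
\sum k_j\leq0.108\,g,\qquad \sum l_j+\sum k_j\ \text{ is even}.
\]
We consider the operators
\begin{equation}\label{sigma}
  \sigma=\sum_{\alpha\in\mathcal I}c_\alpha\;\partial_\xi^{\,\mu}\;
  \partial_{z^{k_1}w^2}\cdots\partial_{z^{k_{3t}}w^2}\;D_{l_1}\cdots D_{l_{4t}},
  \qquad c_\alpha\in\Q .
\end{equation}
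Let $\mathcal D$ be the set of integers $d$ with
$0.6895\,g\leq d\leq0.69\,g$ and $g-1-d\equiv\mu+t\pmod2$.

\begin{prop}\label{exists}
  For all large $g$ there are coefficients $c_\alpha$, not all zero,
  such that $\sigma$ is $d$-admissible for every $d\in\mathcal D$.
\end{prop}

\begin{proof}
  Condition (1) of Definition \ref{admissible} holds because
  $d-n_\alpha\leq0.499\,g$. For (2), the height of a monomial of
  $s_\alpha$ plus $3n_\alpha$ is at most $1.068\,g+3t$ and is congruent
  to $\mu+t$, while $3d-g-1\geq1.0685\,g-1$. For (3) with $\zeta=1$ it
  suffices that $\widetilde\sigma$ have depth greater than $0.69\,g$.
  The case $\zeta=-1$ then follows, since
  $\iota\widetilde\sigma=\pm\widetilde\sigma$. We count the linear
  conditions that this imposes.

  For fixed $j$, the number of multisets of $j$ non-negative integers
  with sum at most $S$ is asymptotic to $S^j/j!^2$. Hence
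  \[
  |\mathcal I|\sim\frac{(0.192^{4t}-0.191^{4t})\,0.108^{3t}}{2\,(4t)!^2\,(3t)!^2}\,g^m .
  \]
  We have $0.192=4^2\cdot0.012$, $0.108=3^2\cdot0.012$ and
  $0.588=7^2\cdot0.012$. Also $\binom{m}{3t}4^{4t}3^{3t}\geq7^m/(m+1)$,
  as it is the largest term of $(4+3)^m$. So for large $g$
  \[
  |\mathcal I|\geq\frac{0.588^m}{4(m+1)^2}\cdot\frac{g^m}{m!^2}.
  \]

  At $\varphi=w$, the operator $\partial_s\circ D_l$ agrees with
  $\partial_{s'}$, where $s'$ is the sum of $s\cdot z^lw$ and the image
  of $s$ under the derivation of $\Sym V$ extending $z^l$. Applying this
  $4t$ times shows that
  \[
  \widetilde\sigma\in\xi^{\mu-m}\cdot\Sym^{\leq3m}V_0\cdot\Sym^{\leq m}V .
  \]
  Consider this space modulo elements of depth greater than $0.69\,g$.
  By Lemma \ref{depth}, the last factor matters only up to depth
  $0.69\,g-2(\mu-m)=0.578\,g+O(1)$. So the quotient has dimension at
  most
  \[
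  (1+o(1))\binom{3m+3}{3}\,0.578^m\,\frac{g^m}{m!^2}.
  \]
  By \eqref{t} this is smaller than $|\mathcal I|$ for large $g$.
\end{proof}

\section{From syzygies to non-zero Massey products}

We now show that some $\tau_N$ detects every operator \eqref{sigma}
whose coefficients are not all zero. The plan is to choose $\Phi$ so
that it vanishes to high order along
\[
\X=C\times V_0 .
\]
It then absorbs all the derivatives in $\sigma$ other than
$\partial_\xi^{\,\mu}$.

Call a polynomial in the $v_{\nu,l}$ \emph{even} or \emph{odd} if all
its monomials have even or odd weight. The involution
$(w,\varphi)\mapsto(-w,\iota\varphi)$ of $\X$ sends $x$ to $-x$ and
$v_{\nu,l}$ to $(-1)^lv_{\nu,l}$.

The operator $\mathcal L=(x^2-4)\partial_x^2+x\partial_x$ acts on $V$.
If $w=2\cos\vartheta$ then $x=2\cos3\vartheta$ and
$\mathcal L=-\frac19\partial_\vartheta^2$. So the polynomials
$\cos n\vartheta$ with $3\nmid n$ form a basis of eigenvectors, with
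eigenvalues $n^2/9$. Put
\[
\Pi=\prod_{n\in\{1,2,4,5,7\}}(\mathcal L-n^2/9).
\]
It preserves the filtration by degree and commutes with $\iota$. Its
kernel consists of the classes of degree at most $7$, and equals
$V_0+zV_0$. From $z^lx=xz^l-lz^{l+1}$ we get
\[
z^l\mathcal L=l^2z^l+(1-2l)xz^{l-1}+(x^2-4)z^{l-2}\qquad(l\geq2).
\]
Iterating, we find for $l\geq10$ that
\begin{equation}\label{rec}
  z^l\Pi=\sum_{k=0}^{10}C_k(l,x)\,z^{l-k}.
\end{equation}
Here $C_k$ is a polynomial of degree at most $10-k$ in $l$. In $x$ it
has degree at most $k$ and the parity of $k$. The part of
$\sum C_kS^k$ of total degree $10$ in $l$ and $S$ is
$((l-xS)^2-4S^2)^5$.

\begin{lem}\label{field}
  For $\nu=2,3$ there are an odd polynomial $U_\nu$ and an even
  polynomial $Q_\nu$ in the $v_{\nu,l}$ such that $Q_\nu\not\equiv0$ and
  $x=U_\nu/Q_\nu$ on $\X$.
\end{lem}

\begin{proof}
  Let $K$ be the function field of $\X$, and $K_0$ the subfield
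  generated by the $v_l=v_{\nu,l}$. Let $S$ be the shift
  $v_l\mapsto v_{l-1}$. The operators in the skew polynomial ring
  $K(l)[S]$ that kill the sequence $(v_l)$ for large $l$ form a left
  ideal. By \eqref{rec} it contains $\sum C_kS^k$. Let
  $\mathcal R=1+\sum_{k=1}^nf_k(l)S^k$ be its generator. Then $n\geq1$,
  since no $v_l$ is zero. The sequence takes values in $K_0$, so
  expanding a recurrence in a basis of $K$ over $K_0$ shows that
  $f_k\in K_0(l)$.

  Give $l$ and $S$ degree one. The associated graded ring of $K(l)[S]$
  is a commutative domain, so the leading form of $\mathcal R$ divides
  $((l-xS)^2-4S^2)^5$. The latter has full order $10$ in $S$ and a
  non-zero constant term. Hence the leading form of $\mathcal R$ is a
  product of exactly $n$ factors $1-(x\pm2)S/l$. Its coefficient of
  $S/l$ is $-nx$ plus an integer, so $x\in K_0$.

  Write $x=U/Q$, and let a bar denote the involution. Then
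  $x=(U\bar Q-\bar UQ)/2Q\bar Q$ has the required form.
\end{proof}

For $l\geq10$ define a polynomial in the $v_{\nu,k}$ by
\[
E_{\nu,l}=Q_\nu^{10}\sum_kC_k(l,U_\nu/Q_\nu)\,v_{\nu,l+1-k}.
\]
It is either even or odd, and its monomials have weight $l+O(1)$.

\begin{lem}\label{normal}
  The function $E_{\nu,l}$ on $C\times V$ vanishes on $\X$. Along $\X$,
  its derivative in the direction $\chi\in V$ is
  $Q_\nu^{10}\,Y_\nu(z^l\Pi z\chi)/Y_\nu(\varphi)$.
\end{lem}

\begin{proof}
  By \eqref{rec},
  $\sum_kC_k(l,x)Y_\nu(z^{l+1-k}\varphi)=Y_\nu(z^l\Pi z\varphi)$, which
  vanishes for $\varphi\in V_0$. This gives the first claim. It also
  gives the second, except for a term that comes from differentiating
  $U_\nu/Q_\nu$. That term is a multiple of
  $\sum_k\partial_xC_k\cdot Y_\nu(z^{l+1-k}\varphi)$. Differentiating
  the vanishing sum along $C$ shows that this equals
  $-Y_\nu(z^l\Pi\varphi)$, which is also zero on $\X$.
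\end{proof}

The next lemma says that these derivatives see every tensor, without
loss of weight. We say that $z^kw$ and $z^kw^2$ have \emph{level} $k$,
and we add levels in monomials.

\begin{lem}\label{zero}
  Let $s\in\Sym^mV$ be a non-zero combination of monomials of level at
  most $n$. Then there are $\nu_j\in\{2,3\}$ and $l_j\geq10$, with
  $\sum l_j\leq n+10m$, such that the product of the $m$ linear
  functionals $Y_{\nu_j}(z^{l_j}\,\cdot\,)$ pairs with $s$ to a non-zero
  function on $C$.
\end{lem}

\begin{proof}
  We claim that the $2k+2$ functionals $Y_\nu(z^l\,\cdot\,)$ with
  $10\leq l\leq10+k$ are independent, over the function field of $C$, on
  the elements of level at most $k$. Take leading coefficients at a
  point at infinity, where $(w_1:w_2:w_3)=(1:\omega:\omega^2)$ and
  $\omega$ is a primitive cube root of unity. For $i=1,2$ the leading
  coefficient of $Y_\nu(z^{l+j}w^i)$ is
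  \[
  (1-\omega^{(\nu-1)i})\,\frac{\Gamma(i/3+1)}{\Gamma(i/3+1+l+j)} .
  \]
  The $2\times2$ matrix $(1-\omega^{(\nu-1)i})$ is invertible. So is the
  matrix $(1/\Gamma(c+l+j))_{l,j}$ for $c>0$: after multiplying row $l$
  by $\Gamma(c+l+k)$, column $j$ is a polynomial in $l$ of degree $k-j$.
  This proves the claim.

  For each $k$ we can therefore choose two vectors of level at most $k$
  that are killed by the functionals with $l<10+k$ and are dual to the
  two with $l=10+k$. These vectors form a basis over the function field,
  adapted to the level. Expand $s$ in it, and take a monomial of the
  least level that occurs. The corresponding product of functionals
  pairs non-trivially with this monomial and kills all the others in
  $s$.
\end{proof}

Two further lemmas will deal with the derivatives along $V_0$.

\begin{lem}\label{even}
  Every polynomial of degree at most $\delta$ in $p/q$ and $r/q$ is the
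  restriction to $P_+\times V_0$ of an even polynomial in the
  $v_{3,l}$, whose weights are bounded in terms of $\delta$. There is
  also an even polynomial $H_1$ in the $v_{3,l}$ that vanishes on $\X$
  to order exactly one along $P_+\times V_0$.
\end{lem}

\begin{proof}
  Let $\ell_l(\varphi)$ be the value of $Y_3(z^l\varphi)$ at $P_+$. Then
  $\ell_0=3q$ on $V_0$, and
  \[
  \ell_l(\varphi)=\frac1{l!}\int_{-2}^1(-2-x(w))^l\varphi'(w)\,dw .
  \]
  Suppose that this vanishes for all even $l\geq2$. By the Weierstrass
  theorem, the push-forward of $d\varphi$ under $x:[-2,1]\to[-2,2]$ is
  zero. So $\varphi$ takes equal values at the two preimages of each
  point, and $\varphi=0$ in $V$. Hence the $\ell_l$ with $l\geq2$ even
  span the dual of $V_0$, which proves the first claim.

  Write $\ell_0=\sum c_l\ell_l$ on $V_0$, with $l\geq2$ even, and put
  $H_1=1-\sum c_lv_{3,l}$. At $P_+$ we have $dw_3=0$, so
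  $dY_3(\chi)=\chi'(1)\,dw_1$. Also $(z^l\varphi)'(1)=0$ for $l\geq1$.
  So $H_1$ vanishes at $P_+$ with derivative $\varphi'(1)/3q\not\equiv0$.
\end{proof}

\begin{lem}\label{gamma}
  For each $\delta$ there is a $\delta'$ with the following property.
  Let $a,b,\mu>\delta'$ be integers, and let $f\neq0$ be a polynomial of
  degree at most $\delta$ in $p/q$ and $r/q$. Then there is a monomial
  $f'$ in $p/q$ and $r/q$, of degree at most $\delta'$, such that
  $\partial_\xi^{\,\mu}(p^{-a}q^{-b}ff')$ is non-zero at $(1,1,0)$.
\end{lem}

\begin{proof}
  Write $(u)_k$ and $[u]_k$ for rising and falling factorials. Let
  $M(j,k)$ be the value of
  $\partial_\xi^{\,\mu}\big(p^{-a}q^{-b}(p/q)^j(r/q)^k\big)$ at
  $(1,1,0)$. By \eqref{xi} and homogeneity,
  \[
  M(j,k)=27^{\mu-k}\,[\mu]_k\,(a-j)_{2\mu-2k}\,(b+j+k)_{\mu-k}\,(a+b+3\mu-2k)_{2k}.
  \]
  This is positive for $0\leq j<a$ and $0\leq k\leq\mu$. The ratio
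  $M(J+j,K+k)/M(J,K)$ is the following rational function of $J$ and $K$:
  \[
  \frac{[\mu-K]_k\,[a-J-1]_j\,(b+J+\mu)_j\,[a+b+3\mu-2K-1]_{2k}}
  {27^k\,[a-J+2\mu-2K-1]_{j+2k}\,(b+J+K)_{j+k}} .
  \]

  We claim that these functions, for $j+k\leq\delta$, are linearly
  independent. In a non-trivial linear relation, let $j_0$ be the least
  $j$ that occurs. Divide by $[a-J-1]_{j_0}$ and set $J=a-1-j_0$. Only
  the terms with $j=j_0$ remain, and none of them becomes zero. Let
  $k_0$ be the largest $k$ among them. If $k_0=0$ there is only one
  term. Otherwise the term with $k=k_0$ has a pole at $K=2-a-b-k_0$, and
  the others do not. Either way we have a contradiction.

  So the combination of these ratios given by the coefficients of $f$ is
  a non-zero rational function. The degree of its numerator is bounded
  in terms of $\delta$. It is therefore non-zero at some pair $(J,K)$ of
  bounded non-negative integers, and we take $f'=(p/q)^J(r/q)^K$.
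\end{proof}

\begin{prop}\label{detect}
  Let $g$ be large, and let $\sigma$ be an operator \eqref{sigma} whose
  coefficients are not all zero. Then $\tau_N(\Phi)\neq0$ for some odd
  $N$ with $3\leq N\leq2g-5$, some $d\in\mathcal D$, and some $\Phi$
  that is homogeneous of weight $g-1-d$.
\end{prop}

\begin{proof}
  For $\varphi\in V_0$ put
  \[
  s(\varphi)=\sum_\alpha c_\alpha\prod_j(z^{k_j}w^2)\prod_j(z^{l_j}\varphi)\in\Sym^mV .
  \]
  If a function $f$ vanishes to order $m$ along $V_0$, then $\sigma(f)$
  is computed in two stages. First pair the $m$-th derivative of $f$ at
  $\varphi\in V_0$ with $s(\varphi)$. Then apply $\partial_\xi^{\,\mu}$
  at $\varphi=w$.

  The tensor $s(w)$ is non-zero, and its monomials have level at most
  $0.3\,g$. The map $\Pi z$ is injective on the span of the basis
  vectors of level at least $2$, and it raises the level by at most one.
  Apply Lemma \ref{zero} to the image of $s(w)$ under $\Pi z$. We obtain
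  pairs $(\nu_j,l_j')$, with $n=\sum l_j'\leq0.3\,g+O(1)$, such that
  \[
  F_0=\Big\langle\prod_{j=1}^mp_{\nu_j}(z^{l_j'}\Pi z\,\cdot\,),\ s(\varphi)\Big\rangle
  \]
  is a non-zero function on $\X$. Put $E=\prod_jE_{\nu_j,l_j'}$. By
  Lemma \ref{normal} it vanishes to order $m$ along $\X$, and its $m$-th
  derivative pairs with $s(\varphi)$ to give
  \[
  F=F_0\prod_jQ_{\nu_j}^{10}/p_{\nu_j}(\varphi)\not\equiv0 .
  \]

  The function $F_0$ is a polynomial of degree at most
  $3n+0.9\,g+O(1)$ on $C$. It is preserved up to sign by the involution
  of $\X$, because $\sum l_j+\sum k_j$ has constant parity on
  $\mathcal I$. So it vanishes to the same order along $P_+\times V_0$
  and $P_-\times V_0$. A non-zero polynomial of degree $u$ has at most
  $2u$ zeros on a conic. Hence the form $\eta=F\,Q_2Q_3\,dx$ vanishes
  along $P_+\times V_0$ to an order $n_0$ with
  \[
  0\leq n_0\leq3n+0.9\,g+O(1).
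  \]

  Choose $\epsilon\in\{0,1\}$ so that $n_0+\epsilon$ is even, and
  consider
  \[
  \Psi=E\cdot H_0\cdot H_1^{\epsilon}\cdot v_{2,L}\cdot H_2,\qquad H_0=U_2Q_3-U_3Q_2 .
  \]
  Here $H_1$ is as in Lemma \ref{even}, and $H_2$ is an even polynomial
  of bounded weight in the $v_{3,l}$, to be chosen below. The integer
  $L$ is chosen so that $|n+L-0.3102\,g|\leq1$ and the weights of the
  monomials of $\Psi$ are congruent to $\mu+t$ modulo $2$. These weights
  are $0.3102\,g+O(1)$, so each is $g-1-d$ for some $d\in\mathcal D$. It
  is therefore enough to show that $\tau_N(\Psi)\neq0$.

  Let $d_3$ be the derivation that applies $d$ to the $v_{3,l}$ and
  kills the $v_{2,l}$. The form in \eqref{tau} for $\Psi$ is
  \[
  Y_2^{-N}Y_3^{-N'}\big(d_3\Psi-N'\Psi\,dY_3/Y_3\big).
  \]
  Each $d_3E_{\nu,l}$ vanishes on $\X$, since $E_{\nu,l}$ does and
  involves only one value of $\nu$. By Lemma \ref{field}, $H_0$ vanishes
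  on $\X$, and $d_3H_0=-Q_2Q_3\,dx$ there. So all terms vanish to order
  $m+1$ along $\X$ except the one in which $d_3$ falls on $H_0$. This
  gives
  \[
  \tau_N(\Psi)=-\partial_\xi^{\,\mu}\Res_{P_+}
  \big(Y_2^{-N}Y_3^{-N'}H_1^{\epsilon}\,v_{2,L}\,H_2\,\eta\big)\Big|_{\varphi=w}.
  \]

  We have $Y_2=(w_1-w_2)p_2$. Since $T^+(z^L\varphi)=z^LT^+\varphi$, the
  leading term of $v_{2,L}$ at $P_+$ is a non-zero constant times
  $(w_1-w_2)^{2L}$. Take
  \[
  N=n_0+\epsilon+2L+1 .
  \]
  This is odd. From the bounds on $n$ and $n_0$ we get
  $0.02\,g\leq N\leq1.83\,g$ for large $g$. With this choice the pole is
  at most simple, and the residue is
  \[
  p^{-a}q^{-b}f\cdot H_2|_{P_+}.
  \]
  Here $a=N+O(1)$ and $b=N'+O(1)$, and $f$ is a non-zero polynomial in
  $p/q$ and $r/q$ of degree $O(1)$ that does not depend on $H_2$.
  Indeed, $F_0$ is homogeneous of degree $4t$ in $\varphi$, and the
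  other factors of $H_1^\epsilon\eta$ are homogeneous of bounded degree,
  with powers of $p_2$ and $p_3$ as denominators.

  The integers $a$, $b$ and $\mu$ tend to infinity with $g$, so Lemma
  \ref{gamma} applies. By Lemma \ref{even} we can choose $H_2$, of
  bounded weight, to restrict to the monomial $f'$ that it provides.
  Then $\tau_N(\Psi)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  Let $g$ be large, and take $\sigma$ from Proposition \ref{exists}.
  Proposition \ref{detect} gives $d\in\mathcal D$ and a polynomial
  $\Phi$ of weight $g-1-d$ with $\tau_N(\Phi)\neq0$. Since $\sigma$ is
  $d$-admissible, Proposition \ref{residue} shows that the Massey
  product of its syzygy of degree $d$ does not contain zero. Hence
  $\M_g$ is not formal.

  Let $\pi:X\to\M_g$ be a finite cover or the universal curve. Then
  $\pi^*$ has an $H^*(\M_g)$-linear left inverse, namely a multiple of
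  the transfer or of $u\mapsto\pi_*(\psi u)$. This left inverse carries
  the Massey product on $X$ into the Massey product on $\M_g$; compare
  \cite{MSZ}. So the Massey product on $X$ does not contain zero either.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem{BFMT} I. Biswas, M. Fern\'andez, V. Mu\~noz and A. Tralle, \emph{On formality of Sasakian manifolds}, J. Topol. 9 (2016).

\bibitem{Ca} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008); arXiv:0707.1352.

\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987).

\bibitem{CN} D. Crowley and J. Nordstr\"om, \emph{The rational homotopy type of $(n-1)$-connected manifolds of dimension up to $5n-3$}, J. Topol. 13 (2020).

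\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin and L. Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem{Fa} C. Faber, \emph{A non-vanishing result for the tautological ring of $\M_g$}, arXiv:math/9711219.

\bibitem{GKLS} E. Garcia-Failde, R. Kramer, D. Lewa\'nski and S. Shadrin, \emph{Half-spin tautological relations and Faber's proportionalities of kappa classes}, SIGMA 15 (2019).

\bibitem{GP} E. Getzler and R. Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998).

\bibitem{GNPR} F. Guill\'en Santos, V. Navarro, P. Pascual and A. Roig, \emph{Moduli spaces and formal operads}, Duke Math. J. 129 (2005).

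\bibitem{Ko} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem{LZ} E. Li and W. Zheng, \emph{Hodge--Riemann relations for nef bundles}, arXiv:2610.37650.

\bibitem{LX} K. Liu and H. Xu, \emph{A proof of the Faber intersection number conjecture}, J. Differential Geom. 83 (2009).

\bibitem{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem{MSZ} A. Milivojevi\'c, J. Stelzig and L. Zoller, \emph{Formality is preserved under domination}, preprint, 2023.

\bibitem{Mu} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem{PP} R. Pandharipande and A. Pixton, \emph{Relations in the tautological ring of the moduli space of curves}, arXiv:1301.4561.

\bibitem{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\Mb_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

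\bibitem{Pi1} A. Pixton, \emph{Conjectural relations in the tautological ring of $\Mb_{g,n}$}, arXiv:1207.1918.

\bibitem{Pi2} A. Pixton, \emph{The tautological ring of $\M_{25}$ is not Gorenstein}, arXiv:2609.15949.

\bibitem{Vo} A. Voronov, \emph{Stability of the rational homotopy type of moduli spaces}, arXiv:alg-geom/9708019.

\end{thebibliography}

\end{document}
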